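\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Counting in acylindrically hyperbolic groups]{Renewal structures and counting limit theorems in acylindrically hyperbolic groups}
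\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group with any finite generating set. For every nonelementary action of $G$ on a hyperbolic space, we show that the displacement and the translation length of a uniformly chosen element of length $n$ concentrate exponentially around a single positive multiple of $n$ and satisfy a central limit theorem. In particular, loxodromic elements are exponentially generic. No automatic structure on the group and no properness condition on the action is assumed. We also prove that $G$ has purely exponential growth, with an asymptotic formula for the size of spheres, and that its infinite index subgroups have density zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$, acting by isometries on a geodesic Gromov hyperbolic space $X$ with basepoint $x$. Write $|g|$ for word length, $d_G$ for the word metric, and $S_n$ and $B_n$ for the sphere and the ball of radius $n$. An element $g$ is \emph{loxodromic} if its translation length $\tau_X(g)=\lim_j d_X(x,g^jx)/j$ is positive. The action is \emph{nonelementary} if there are two loxodromics with disjoint fixed point sets in $\partial X$. We do not require $X$ to be proper or separable. The question studied here is: \emph{what are the displacement and the translation length of an element drawn uniformly from $S_n$?}

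Two kinds of answer are available. Gekhtman, Taylor and Tiozzo \cite{GTT20} allow every nonelementary action, and show that translation length is generically at least linear in $n$. They need a finite automaton that recognizes a geodesic normal form for $(G,S)$, and this restricts both the group and the generating set. Choi \cite{Choi} and Ding--Yang \cite{DY} allow every finite generating set of an acylindrically hyperbolic group, but they need the action on $X$ itself to have a WPD (weakly properly discontinuous) element. We remove both restrictions, and replace the lower bounds by limit laws. Below, $\cN_\sigma$ is the centered Gaussian law of variance $\sigma^2$, and $\cN_0$ is the Dirac mass at $0$.

\begin{theorem}\label{T:main}
Let $G$ be an acylindrically hyperbolic group, $S$ any finite symmetric generating set, and $G\curvearrowright X$ any nonelementary action on a geodesic hyperbolic space. There are $\ell>0$ and $\sigma\ge0$ such that the following hold for both $F(g)=d_X(x,gx)$ and $F(g)=\tau_X(g)$.
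\begin{enumerate}
\item For every $\epsilon>0$ there are $C,c>0$ such that, for all $n$,
\[
\frac{\#\{g\in S_n : |F(g)-\ell n|>\epsilon n\}}{\#S_n}\le Ce^{-cn}.
\]
In particular, the proportion of non-loxodromic elements decays exponentially.
\item For $g$ uniform in $S_n$, the law of $(F(g)-\ell n)/\sqrt n$ converges to $\cN_\sigma$.
\item If $\sigma=0$, then $g\mapsto gx$ is a quasi-isometric embedding. In particular, $\sigma>0$ whenever $G$ is not hyperbolic.
\end{enumerate}
Statements (1) and (2) also hold with $B_n$ in place of $S_n$.
\end{theorem}

Some hypothesis on $G$ is necessary: loxodromics are not generic for the action of $F_2\times F_3$ on the tree of the first factor \cite[Example 1]{GTT20}.

The method also determines the size of spheres. Let $\lambda=\lim_n(\#S_n)^{1/n}$ be the growth rate.

\begin{theorem}\label{T:growth}
Let $(G,S)$ be as in Theorem \ref{T:main}. There are a periodic sequence $c_n\ge1$ and a number $\lambda_1<\lambda$ such that
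\[
\#S_n=c_n\lambda^n+O(\lambda_1^n).
\]
In particular $G$ has purely exponential growth, that is, $\#B_n\asymp\lambda^n$.
\end{theorem}

Purely exponential growth was asked for mapping class groups and $\mathrm{Out}(F_N)$ in \cite[Question 1.7]{Choi}, and is recorded as open for acylindrically hyperbolic groups in \cite{DY}. The period cannot be dropped: for $\Z/2*\Z/3$, generated by the nontrivial elements of the factors, $c_n$ alternates between $2$ and $3/\sqrt2$.

\begin{theorem}\label{T:sub}
Let $(G,S)$ be as in Theorem \ref{T:main}, and let $H<G$ have infinite index. Then $\#(H\cap S_n)/\#S_n\to0$, and likewise for balls.
\end{theorem}

\subsection{General framework and results}
The finite graph structures of \cite{GTT20} are replaced here by a coding with countably many loops, in which long loops are exponentially rare. Say that $\Omega\subseteq G$ has a \textbf{growth gap} if $\sum_{g\in\Omega}s^{|g|}<\infty$ for some $s>1/\lambda$.

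\begin{definition}\label{D:renewal}
A \textbf{renewal structure} for $(G,S)$ consists of a set $E\subseteq G$, a finite nonempty set $V$, and for each $v\in V$ three subsets $A_v,\Lambda_v,Z_v$ of $G$ and a weight $w_v$, subject to the following.
\begin{enumerate}
\item[(R1)] The set $\Lambda_v$ freely generates a monoid $\Gamma_v\subseteq G$, whose elements we call \emph{loops}. The weight $w_v\colon\Gamma_v\cup Z_v\to\Z$ is additive on $\Gamma_v$ and positive on $\Lambda_v$, and $w_v(g)-|g|$ is bounded.
\item[(R2)] The map $(v,a,u,z)\mapsto auz$ is a bijection from $\bigsqcup_v A_v\times\Gamma_v\times Z_v$ onto $G\setminus E$, and $|auz|=|a|+w_v(u)+w_v(z)$.
\item[(R3)] The sets $E,A_v,\Lambda_v,Z_v$ have a growth gap, and $\sum_{u\in\Lambda_v}\lambda^{-w_v(u)}=1$.
\end{enumerate}
The structure is \textbf{thick} if in addition:
\begin{enumerate}
\item[(T1)] there is a finite set $\Phi\subseteq G$ with $\Gamma_v\subseteq\Gamma_{v'}\Phi$ for all $v,v'\in V$;
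\item[(T2)] each $\Gamma_v$ generates a finite index subgroup of $G$, and has unbounded orbits in every isometric action in which $G$ has unbounded orbits.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:framework}
If $\lambda>1$ and $(G,S)$ has a thick renewal structure, then the conclusions of Theorems \ref{T:growth} and \ref{T:sub} hold. So do parts (1) and (2) of Theorem \ref{T:main}, on spheres and on balls, for every nonelementary action on a geodesic hyperbolic space.
\end{theorem}

The main point of the paper is that this hypothesis, unlike the existence of a geodesic automaton, holds automatically.

\begin{theorem}\label{T:structure}
An acylindrically hyperbolic group has a thick renewal structure for every finite symmetric generating set.
\end{theorem}

Acylindrically hyperbolic groups contain free subgroups of rank two, so $\lambda>1$. Thus these two theorems give everything above except Theorem \ref{T:main}(3), which is proved in Section \ref{S:variance}.

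Theorem \ref{T:framework} is proved in Sections \ref{S:loops}--\ref{S:sub}. The proof of Theorem \ref{T:structure} has three steps. In Section \ref{S:gates} we cut each element along a chain of \emph{gates}, which are translates of a fixed piece of a WPD axis. In Section \ref{S:gap} we observe that elements with a fixed number of gates generate a free semigroup. This gives purely exponential growth, and then a growth gap for elements with few gates. A geodesic need not pass near a gate, so in Section \ref{S:construction} we select \emph{cone gates}, which no geodesic can avoid. Across these, word length is computed exactly by an automaton with finitely many states and countably many letters.

\section{Applications}

\subsection{Relatively hyperbolic groups and graph products}
A group which is not virtually cyclic is acylindrically hyperbolic if it is hyperbolic relative to proper subgroups \cite{Osin}, or a graph product of nontrivial groups over a finite graph that has at least two vertices and is not a join \cite{MO}, or has a strongly contracting element in a Cayley graph \cite{BBF}. Hence Theorems \ref{T:main} and \ref{T:sub} contain Theorems 1.1 and 1.2 of \cite{GTT20}. They remove the assumptions made there on the generating set, the parabolic subgroups, the vertex groups and the Patterson--Sullivan measure. For instance, lengths of closed geodesics in a cusped hyperbolic manifold of finite volume satisfy a nondegenerate central limit theorem for every generating set of the fundamental group. In \cite{GTT22} the generating set has to be enlarged in general.

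\subsection{Mapping class groups and $\mathrm{Out}(F_N)$}
Theorem \ref{T:main} applies to the mapping class group of a closed surface of genus at least two acting on the curve graph \cite{MM}, and to $\mathrm{Out}(F_N)$, $N\ge3$, acting on the free factor complex \cite{BF}. In every word metric, translation length obeys a law of large numbers and a central limit theorem with $\sigma>0$. The theorem applies equally to actions with no WPD element. An example is the action on a Cayley graph of a nonelementary hyperbolic quotient with infinite kernel.

\subsection{Conjugacy growth}
Ding and Yang \cite{DY} prove that the number of conjugacy classes meeting $B_n$ is comparable to $\#B_n/n$. They deduce that the conjugacy growth series is transcendental, provided that the growth is purely exponential. Theorem \ref{T:growth} supplies this hypothesis. Together with their work it therefore proves the conjecture of Antol\'in and Ciobanu \cite{AC}: the conjugacy growth series of an acylindrically hyperbolic group is transcendental for every finite symmetric generating set. This is the only place where we rely on the preprint \cite{DY}.

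\subsection{Previous results}
For arbitrary nonelementary actions, genericity of loxodromics was proved for hyperbolic groups in \cite{GTT18} and for groups with suitable graph structures in \cite{GTT20}. A central limit theorem was proved in \cite{GTT22} for groups with a thick bicombing. That paper covers hyperbolic groups, where it shows that $\sigma=0$ exactly when $d_X(x,gx)-\ell|g|$ is bounded. See \cite{CF,CS} for related limit laws in hyperbolic groups. The general theorems of \cite{GTT20,GTT22} also count paths in non-geodesic graph structures, a different problem which we do not address.

Choi \cite{Choi} proved genericity for actions with a WPD element. Ding and Yang \cite{DY} made it exponential and obtained a linear lower bound on translation length. Neither paper gives a limiting drift. Purely exponential growth is due to Coornaert \cite{Coo} for hyperbolic groups, and to Yang \cite{Yang} when the Cayley graph has a strongly contracting element. Theorem \ref{T:sub} was proved for hyperbolic groups in \cite{GMM} and extended in \cite{GTT20}.

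Several ideas below are borrowed. Random walks on loops, thickness, and the halving argument for translation length come from \cite{GTT18,GTT20,GTT22}, and the comparison of components goes back to \cite{CF}. Proposition \ref{P:exact} is a form of the modified projections of \cite{BBFS}, and Lemma \ref{L:cross}(a) is a form of Sisto's geometric separation \cite{Sisto}. Lemma \ref{L:back} and Proposition \ref{P:gap} are versions of the anchored length estimate and the growth gap of \cite{DY}; we prove the forms that we need. Cone gates are modeled on the cone points of Ornstein--Zernike theory \cite{CIV}, and our states on Cannon's cone types \cite{Cannon}. A renewal structure for random walks on surface groups appears in \cite{HMM}.

\section{Background material}

Throughout, $C$ and $c$ are positive constants which may change from line to line.

\subsection{Growth}
Since $\#S_{m+n}\le\#S_m\,\#S_n$, we have $\#S_n\ge\lambda^n$ for all $n$. The next remark is standard in the study of Poincar\'e series; compare \cite{DOP}.

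\begin{lemma}\label{L:code}
If $\Omega\subseteq G$ freely generates a subsemigroup, then $\sum_{u\in\Omega}\lambda^{-|u|}\le1$.
\end{lemma}

\begin{proof}
For $0<s<1/\lambda$ we have $\sum_{j\ge1}\big(\sum_{u\in\Omega}s^{|u|}\big)^j\le\sum_{g\in G}s^{|g|}<\infty$. So $\sum_\Omega s^{|u|}<1$, and we let $s\to1/\lambda$.
\end{proof}

\subsection{Hyperbolic spaces}
Let $(y,z)_x$ denote the Gromov product in $X$, and fix $\delta$ such that $(y,z)_o\ge\min\{(y,y')_o,(y',z)_o\}-\delta$ for all points. The following two facts are well known.

\begin{lemma}\label{L:chain}
Let $g,h$ be isometries of $X$ with $(g^{-1}x,hx)_x\le r$ and $(h^{-1}x,gx)_x\le r$. If $d_X(x,gx)$ and $d_X(x,hx)$ exceed $2(r+\delta)$, then $\tau_X(gh)\ge d_X(x,gx)+d_X(x,hx)-4(r+\delta)>0$.
\end{lemma}

\begin{proof}
Let $x_0,x_1,\dots$ be the sequence $x,gx,ghx,ghgx,\dots$, so that $(x_{i-1},x_{i+1})_{x_i}\le r$. If $(x_0,x_i)_{x_{i-1}}\le r+\delta$, then $(x_0,x_{i-1})_{x_i}>r+\delta$, and hyperbolicity gives $(x_0,x_{i+1})_{x_i}\le r+\delta$. By induction, $d_X(x_0,x_{i+1})\ge d_X(x_0,x_i)+d_X(x_i,x_{i+1})-2(r+\delta)$ for all $i$.
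\end{proof}

\begin{lemma}\label{L:semigroup}
A semigroup $\Gamma$ of isometries of $X$ which has unbounded orbits and generates a nonelementary group is itself nonelementary.
\end{lemma}

\begin{proof}
A finite subset of $\partial X$ which is mapped into itself by $\Gamma$, or by $\Gamma^{-1}$, is invariant under $\langle\Gamma\rangle$. So all orbits of $\Gamma$ and $\Gamma^{-1}$ in $\partial X$ are infinite.

Suppose that $\Gamma$ has no loxodromic. Let $g,h\in\Gamma$ both move $x$ by at least $m$. By Lemma \ref{L:chain}, both $(g^{-1}x,gx)_x$ and $(h^{-1}x,hx)_x$ are at least $m/2-\delta$, and so is one of $(g^{-1}x,hx)_x$ and $(h^{-1}x,gx)_x$. Hence $(gx,hx)_x\ge m/2-2\delta$. All divergent sequences in $\Gamma x$ therefore have the same limit in $\partial X$, which is fixed by $\Gamma$. This is a contradiction.

So let $g\in\Gamma$ be loxodromic, with fixed points $g^\pm$. Choose $h,h'\in\Gamma$ such that $hg^+$, $h'^{-1}g^-$, $g^+$, $g^-$ are distinct. For large $n$, the element $hg^nh'$ is loxodromic with fixed points close to $hg^+$ and $h'^{-1}g^-$.
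\end{proof}

\subsection{Random walks}
We use two results on random walks. Positivity of the drift in the first goes back to \cite{MT}.

\begin{theorem}[{\cite[Theorems 1.1 and 2.6, Proposition 2.12]{BMSS}}]\label{T:BMSS}
Let $W_k$ be a random walk on a countable group acting on a geodesic hyperbolic space $X$. Suppose that the support of its step law generates a nonelementary semigroup, and that $d_X(x,W_1x)$ has an exponential moment. Then there is $\ell_0>0$ such that $\PP(|d_X(x,W_kx)-\ell_0k|>\epsilon k)$ decays exponentially in $k$ for each $\epsilon>0$. Moreover
\begin{equation}\label{E:shadow}
\PP\big((W_kx,y)_x\ge r\big)\le Ce^{-cr}\qquad\text{for all }k\ge0,\ r>0,\ y\in X.
\end{equation}
\end{theorem}

Applying this to the reflected walk, we get \eqref{E:shadow} for $W_k^{-1}$ as well.

\begin{theorem}[{\cite[Lemma 3.4, Theorems 4.1 and 4.2]{MS}}]\label{T:MS}
Let $(\xi_i)$ be i.i.d.\ and let $Q_k=Q_k(\xi_1,\dots,\xi_k)$ be real valued, with $\EE Q_1^2<\infty$. Suppose that the variables $Q_{j+k}-Q_j-Q_k(\xi_{j+1},\dots,\xi_{j+k})$ are bounded in $L^2$, and that $Q_k/k\to0$ in probability. Then $\EE Q_k$ is bounded, $\mathrm{Var}(Q_k)/k$ has a finite limit $\sigma_0^2$, and $Q_k/\sqrt k$ converges in law to $\cN_{\sigma_0}$.
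\end{theorem}

\subsection{Axes in acylindrically hyperbolic groups}\label{S:axes}
An acylindrically hyperbolic group has a maximal finite normal subgroup $K$, and the quotient by $K$ is acylindrically hyperbolic with no nontrivial finite normal subgroup. If $K=1$, then $G$ acts on some hyperbolic space with a loxodromic WPD element $f$ such that $\langle f\rangle$ is a maximal virtually cyclic subgroup. For these facts see \cite[Theorem 6.14]{DGO}, \cite[Theorem 1.4]{Osin} and \cite[\S5]{Hull}. This auxiliary action is unrelated to $X$.

Suppose that $K=1$, and call the left cosets of $\langle f\rangle$ \emph{axes}. Identifying $kf^i$ with $i$ makes each axis a copy of $\Z$, up to translation. By \cite[Examples 2.1 and Theorem H]{BBF}, nearest point projections between the axes in the auxiliary space satisfy the projection axioms. For axes $B\ne A$, let $p_A(B)\in A$ be the least point of the projection of $B$ to $A$. This is $G$-equivariant. Put $d^0_A(B,B')=|p_A(B)-p_A(B')|$. The axioms give $t>0$ such that:
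\begin{enumerate}
\item[(P1)] if $A,B,B'$ are distinct and $d^0_A(B,B')>t$, then $d^0_B(A,B')\le t$;
\item[(P2)] for given $B,B'$, only finitely many $A$ have $d^0_A(B,B')>t$.
\end{enumerate}

\section{Behavior of generic loops}\label{S:loops}

Fix a thick renewal structure and a nonelementary action on $X$. We first work at a single $v\in V$, which we often omit from the notation.

By (R3), $\mu(u)=\lambda^{-w(u)}$ is a probability measure on $\Lambda_v$ for which $w(u)$ has an exponential moment. So does $d_X(x,ux)$, by (R1). Let $W_k$ be the random walk with step law $\mu$, let $T_k=w(W_k)$ and $\bar w=\EE T_1$, and let $p=\gcd w(\Lambda_v)$. By (T2) and Lemma \ref{L:semigroup}, $\Gamma_v$ is nonelementary, so Theorem \ref{T:BMSS} applies.

Let $\omega_m=\omega^v_m$ be $\lambda^{-m}$ times the counting measure on the loops of weight $m$. Since $\Gamma_v$ is free,
\[
\omega_m(\Omega)=\sum_{k}\PP(T_k=m,\ W_k\in\Omega).
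\]
The total mass $r_m\le1$ of $\omega_m$ is the probability that $(T_k)$ visits $m$. We have $\sum r_ms^m=(1-\EE s^{T_1})^{-1}$. The function $1-\EE s^{T_1}$ is holomorphic on a disc of radius greater than $1$. Its zeros in the closed unit disc are the $p$-th roots of unity, and they are simple. Hence
\begin{equation}\label{E:renewal}
r_m=\frac p{\bar w}\,\mathbf 1_{p\mid m}+O(e^{-cm}).
\end{equation}

Put $\ell_v=\ell_0/\bar w$, and $\Psi(u)=d_X(x,ux)-\ell_vw(u)$ for $u\in\Gamma_v$. Then
\begin{equation}\label{E:defect}
\Psi(uu')=\Psi(u)+\Psi(u')-2(u^{-1}x,u'x)_x.
\end{equation}
By Theorem \ref{T:BMSS} and Cram\'er's bound for $T_k$, the probability that $|\Psi(W_k)|>\epsilon k$ decays exponentially. In particular $\Psi(W_k)/k\to0$ almost surely. By \eqref{E:defect}, \eqref{E:shadow} and independence, Theorem \ref{T:MS} applies to $Q_k=\Psi(W_k)$. Put $\sigma_v=\sigma_0/\sqrt{\bar w}$.

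\begin{proposition}\label{P:loops}
The following hold.
\begin{enumerate}
\item[(a)] For each $\epsilon>0$, the quantity $\omega_m\{|\Psi|>\epsilon m\}$ decays exponentially in $m$.
\item[(b)] As $m\to\infty$ through multiples of $p$, the law of $\Psi/\sqrt m$ under $\omega_m/r_m$ tends to $\cN_{\sigma_v}$.
\item[(c)] There is $c_0>0$ such that, if $m$ is large, $0<r\le c_0m$, and $b\in G$ has $d_X(x,bx)\le c_0m$, then
\[
\omega_m\{u:\tau_X(ub)<d_X(x,ubx)-4(r+\delta)\}\le Cme^{-cr}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the sum defining $\omega_m$, the terms with $k>m$ vanish. Those with $k<m/(2\bar w)$ have total mass $O(e^{-cm})$ by Cram\'er's bound. Summing the tail bound for $\Psi(W_k)$ over the remaining $k$ gives (a).

For (c), take one of the remaining $k$ and write $W_k=W'W''$ with $W'=W_{\lfloor k/2\rfloor}$. Conditionally on $W''$, \eqref{E:shadow} shows that $(W'^{-1}x,W''bx)_x$ and $((W''b)^{-1}x,W'x)_x$ are at most $r$, outside an event of probability $Ce^{-cr}$. Outside an event of probability $Ce^{-cm}$, both $W'$ and $W''$ move $x$ by at least $\ell_0k/3$. If $c_0$ is small, Lemma \ref{L:chain} now applies to $g=W'$ and $h=W''b$. Sum over $k$.

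For (b), fix a large $A$ and put $k_0=\lfloor m/\bar w-A\sqrt m\rfloor$ and $J=2A\bar w\sqrt m$. By Chebyshev's inequality, the event $\Xi=\{\sqrt m\le m-T_{k_0}\le J\}$ has probability $1-O(A^{-2})$ for large $m$. If $\Xi$ holds and $T_k=m$, then $0\le k-k_0\le J$. We claim that
\[
\max_{0\le j\le J}|\Psi(W_{k_0+j})-\Psi(W_{k_0})|/\sqrt m\to0\quad\text{in probability.}
\]
Use \eqref{E:defect} with $u=W_{k_0}$. The terms $\Psi(W_{k_0}^{-1}W_{k_0+j})$ have maximum $o(J)$ in probability, by the almost sure convergence above. The Gromov products are all at most $m^{1/4}$ with probability tending to $1$, by \eqref{E:shadow}. This proves the claim.

Given the first $k_0$ steps, the probability of visiting $m$ is $r_{m-T_{k_0}}$. By \eqref{E:renewal}, this tends to $p/\bar w$ uniformly on $\Xi$. So for a bounded Lipschitz function $\phi$,
\[
\int\phi(\Psi/\sqrt m)\,d\omega_m=\frac p{\bar w}\,\EE\,\phi\big(\Psi(W_{k_0})/\sqrt m\big)+O(A^{-2})+o(1).
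\]
Since $k_0/m\to1/\bar w$, the expectation tends to $\int\phi\,d\cN_{\sigma_v}$. Let $A\to\infty$.
\end{proof}

\begin{proposition}\label{P:same}
The constants $\ell_v$ and $\sigma_v$ do not depend on $v$.
\end{proposition}

\begin{proof}
By (T1), each $u\in\Gamma_v$ equals $u'b$ with $u'\in\Gamma_{v'}$ and $b\in\Phi$. The weights of $u$ and $u'$ differ by a bounded amount, and so do their displacements. Hence, for every $y\in\mathbb R$,
\[
\omega^v_m\{d_X(x,ux)\ge y\}\le C\sum_{|m'-m|\le C}\omega^{v'}_{m'}\{d_X(x,ux)\ge y-C\}.
\]
Proposition \ref{P:loops}(a) and \eqref{E:renewal} give $\ell_v\le\ell_{v'}$, and equality follows by symmetry. Proposition \ref{P:loops}(b) then gives $\cN_{\sigma_v}[y,\infty)\le C\,\cN_{\sigma_{v'}}[y,\infty)$ for all $y>0$. This forces $\sigma_v\le\sigma_{v'}$, and again equality follows.
\end{proof}

We write $\ell$ and $\sigma$ for the common values.

\section{Generic elements in spheres and balls}\label{S:counting}

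By (R2), every $\Omega\subseteq S_n$ satisfies
\begin{equation}\label{E:count}
\frac{\#\Omega}{\lambda^n}=\frac{\#(\Omega\cap E)}{\lambda^n}+\sum_{v\in V}\ \sum_{a\in A_v,\ z\in Z_v}\lambda^{-|a|-w_v(z)}\,\omega^v_m\{u:auz\in\Omega\},
\end{equation}
where $m=n-|a|-w_v(z)$. By (R1) and (R3), the first term is $O(e^{-cn})$. Also, the coefficients $\lambda^{-|a|-w_v(z)}$ remain summable after multiplication by $e^{c(|a|+|z|)}$, for small $c$.

\subsection{Exact exponential growth}
Take $\Omega=S_n$ and insert \eqref{E:renewal}, which holds trivially for $m<0$. We obtain $\lambda^{-n}\#S_n=c_n+O(e^{-cn})$ with $c_n$ periodic. Since $\#S_n\ge\lambda^n$, we have $c_n\ge1$. This is the conclusion of Theorem \ref{T:growth}.

It follows that $\#S_{n-j}/\#B_n\le C\lambda^{-j}$. So each of our statements for balls follows from the corresponding one for spheres.

\subsection{Large deviations and the central limit theorem}
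An element $g=auz$ is conjugate to $ub$, where $b=za$. The quantities
\[
|d_X(x,gx)-d_X(x,ux)|,\quad |d_X(x,ubx)-d_X(x,ux)|,\quad d_X(x,bx),\quad |n-m|
\]
are all at most $C(|a|+|z|+1)$, and $\tau_X(g)\le d_X(x,ubx)$. Hence, for either choice of $F$ and outside the exceptional set of Proposition \ref{P:loops}(c),
\begin{equation}\label{E:compare}
|F(g)-\ell n-\Psi(u)|\le C(|a|+|z|+r+1).
\end{equation}

To prove Theorem \ref{T:main}(1), apply \eqref{E:count} to $\Omega=\{g\in S_n:|F(g)-\ell n|>\epsilon n\}$, and fix $\eta>0$ small compared with $\epsilon$ and $c_0$. The terms with $|a|+|z|>\eta n$ have exponentially small sum. In the other terms, \eqref{E:compare} with $r=\eta n$ and parts (a) and (c) of Proposition \ref{P:loops} bound the $\omega_m$-measure by $Ce^{-cn}$, uniformly in $a$ and $z$.

To prove Theorem \ref{T:main}(2), let $y$ be a continuity point of $\cN_\sigma$, and let $\Omega=\{g\in S_n:F(g)-\ell n\le y\sqrt n\}$. For fixed $v,a,z$, use \eqref{E:compare} with $r=n^{1/4}$ and parts (b) and (c) of Proposition \ref{P:loops}. They give
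\[
\omega^v_m\{u:auz\in\Omega\}-r_m\,\cN_\sigma(-\infty,y]\to0.
\]
By dominated convergence in \eqref{E:count}, $\#\Omega-\cN_\sigma(-\infty,y]\,\#S_n=o(\lambda^n)$, as required.

\section{Subgroups of infinite index}\label{S:sub}

We finish the proof of Theorem \ref{T:framework}, following the idea of \cite{GMM}. Let $H<G$ have infinite index. By \eqref{E:count} and dominated convergence, it suffices to prove that $\omega^v_m\{u:Hau=Hz^{-1}\}\to0$ for fixed $v,a,z$.

Consider the Markov chain $HaW_k$ on $H\backslash G$. The values of $T_k$ at its visits to $Hz^{-1}$ form a renewal process, possibly delayed or terminating. The quantity above is the probability of a renewal at $m$. By the renewal theorem it tends to $0$, unless the interarrival time has finite mean.

In that case $Hz^{-1}$ is positive recurrent, since $w\ge1$ on $\Lambda_v$. So there is a probability measure $\nu$ on $H\backslash G$ with $\nu(y)=\sum_u\mu(u)\nu(yu^{-1})$ for all $y$. The finite set on which $\nu$ attains its maximum is mapped into itself by $\Lambda_v^{-1}$, and is therefore invariant under $\langle\Gamma_v\rangle$. This subgroup has finite index by (T2). So $H\backslash G$ is finite, a contradiction. \qed

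\section{Gates}\label{S:gates}

From here to the end of Section \ref{S:cone}, $G$ is acylindrically hyperbolic with no nontrivial finite normal subgroup. We use the notation of Section \ref{S:axes}.

\subsection{Exact projections}
To obtain unique decompositions, we need projections that agree exactly rather than coarsely.

\begin{proposition}\label{P:exact}
There are an integer $\theta\ge1$ and a $G$-equivariant family of maps $\pi_A\colon G\to A$, one for each axis, with the following properties. The map $\pi_A$ is the identity on $A$, and has a constant value $\pi_A(B)$ on each axis $B\neq A$. Writing $d_A(\cdot,\cdot)=|\pi_A(\cdot)-\pi_A(\cdot)|$, we have:
\begin{enumerate}
\item[(E1)] if $A\ne B$, $y\in G$ and $d_B(A,y)>\theta$, then $\pi_A(y)=\pi_A(B)$;
\item[(E2)] for $y,y'\in G$, only finitely many $A$ have $d_A(y,y')>\theta$;
\item[(E3)] if $d_G(y,y')\le1$, then $d_A(y,y')\le\theta$ for all $A$.
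\end{enumerate}
\end{proposition}

\begin{proof}
Fix $A$. For distinct axes $B,B'$ other than $A$, write $B\prec B'$ if $d^0_B(A,B')>3t$. We first show that $\prec$ has no cycles. More precisely, if $B_1\prec\dots\prec B_m$ with $m\ge2$, then $B_m\ne B_1$ and $d^0_{B_1}(A,B_m)>2t$. This is clear for $m=2$. For $m>2$, induction gives $B_m\neq B_2$ and $d^0_{B_2}(A,B_m)>2t$, while $d^0_{B_2}(A,B_1)\le t$ by (P1). So $d^0_{B_2}(B_1,B_m)>t$. Then $B_m\ne B_1$, and $d^0_{B_1}(B_2,B_m)\le t$ by (P1), which gives the assertion.

Form a graph on the axes other than $A$ by joining $B$ to $B'$ when $d^0_B(A,B')>6t$ or $d^0_{B'}(A,B)>6t$.

\emph{Claim.} Let $\cP$ be a finite connected set of vertices. Let $O\notin\cP$ be an axis, possibly $A$, with $d^0_B(A,O)\le3t$ for all $B\in\cP$. Then $p_O(\cP)$ has diameter at most $2t$.

We induct on $\#\cP$. Choose a $\prec$-minimal $J\in\cP$, so that $d^0_B(A,J)\le3t$ for all other $B\in\cP$. Each component $\cP'$ of $\cP\setminus\{J\}$ contains a neighbor $B'$ of $J$, and necessarily $d^0_J(A,B')>6t$. By induction $p_J(\cP')$ has diameter at most $2t$. So every $B\in\cP'$ has $d^0_J(A,B)>4t$, and hence $d^0_J(O,B)>t$. By (P1), $d^0_O(J,B)\le t$. This proves the claim.

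Taking $O=A$, we see that $p_A$ varies by at most $2t$ on each component of the graph. For $y$ in an axis $B\ne A$, let $\pi_A(y)$ be the minimum of $p_A$ on the component of $B$. For $y\in A$ let $\pi_A(y)=y$. This family is equivariant, and $|\pi_A(B)-p_A(B)|\le2t$.

Let $\theta\ge10t$. Then (E2) follows from (P2). Property (E1) is immediate if $y\in A\cup B$. Otherwise the axis $B'$ of $y$ has $d^0_B(A,B')>6t$, so it is adjacent to $B$, and (E1) follows. Finally, by (E2) and equivariance, $d_A(y,y')$ is uniformly bounded when $d_G(y,y')\le1$. Increase $\theta$ to obtain (E3).
\end{proof}

\begin{lemma}\label{L:order}
Let $A\ne B$, and suppose that $d_A(y,y')$ and $d_B(y,y')$ exceed $2\theta$. After exchanging $A$ and $B$ if necessary, $\pi_A(B)=\pi_A(y')$ and $\pi_B(A)=\pi_B(y)$.
\end{lemma}

\begin{proof}
One of $d_A(B,y)$ and $d_A(B,y')$ exceeds $\theta$. In the first case (E1) gives $\pi_B(A)=\pi_B(y)$. Then $d_B(A,y')>\theta$, and (E1) gives $\pi_A(B)=\pi_A(y')$. The second case gives the conclusion with $A$ and $B$ exchanged.
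\end{proof}

The next lemma is the analogue of the fact that a finite tree has fewer branch points than leaves.

\begin{lemma}\label{L:branch}
Let $Y\subseteq G$ be finite, and put $Y_A=\{\pi_A(y):y\in Y,\ d_A(1,y)>2\theta\}$. Then $\sum_A\max\{\#Y_A-1,0\}\le\#Y$.
\end{lemma}

\begin{proof}
Add the points of $Y$ one at a time. Suppose that adding $y$ increases the terms of two axes $A\ne B$. By Lemma \ref{L:order}, we may assume $\pi_A(B)=\pi_A(y)$ and $\pi_B(A)=\pi_B(1)$. Some earlier point $y'$ has $d_B(1,y')>2\theta$. By (E1), $\pi_A(y')=\pi_A(B)=\pi_A(y)$. So $\pi_A(y)$ was already in $Y_A$, a contradiction. Thus each point increases the sum by at most $1$.
\end{proof}

\subsection{The chain of gates}
Define $\rho\colon G\to\Z$ by $\pi_{\langle f\rangle}(y)=f^{\rho(y)}$. Put $\rho_k(y)=\rho(k^{-1}y)$, so that $\pi_{k\langle f\rangle}(y)=kf^{\rho_k(y)}$. Let
\[
L=10\theta,\qquad U^-=\{\rho=0\},\qquad U^+=\{\rho=L\},\qquad M=\{u\in U^+:u^{-1}\in U^-\}.
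\]

\begin{definition}
An element $k\in G$ is a \textbf{gate} of the pair $(y,y')$ if $y\in kU^-$ and $y'\in kU^+$. Let $N(g)$ be the number of gates of $(1,g)$. Write $k<k'$ if $k^{-1}k'\in M$, that is, if $k'\in kU^+$ and $k\in k'U^-$.
\end{definition}

\begin{lemma}\label{L:gates}
The following hold.
\begin{enumerate}
\item[(a)] Let $k<k'$. If $|\rho_{k'}(y)|>\theta$, then $y\in kU^+$. If $|\rho_k(y)-L|>\theta$, then $y\in k'U^-$. In particular $k'U^+\subseteq kU^+$ and $kU^-\subseteq k'U^-$, the relation $<$ is a strict partial order, and $M$ is a semigroup.
\item[(b)] The gates of any pair form a finite chain.
\item[(c)] If $y\in kU^-$, then every gate of $(y,k)$ is less than $k$. If $y'\in kU^+$, then $k$ is the least gate of $(k,y')$. If both hold, then the gates of $(y,y')$ are those of $(y,k)$ followed by those of $(k,y')$.
\item[(d)] Given a chain $k_1<\dots<k_r$ and $y\in G$, we have $y\in k_iU^-\cup k_iU^+$ for all but at most two $i$.
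\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the axes through $k$ and $k'$.

(a) Since $M\cap\langle f\rangle=\emptyset$, we have $A\neq A'$. Also $\pi_A(A')=kf^L$ and $\pi_{A'}(A)=k'$. Apply (E1).

(b) A gate $k$ of $(y,y')$ equals $\pi_A(y)$, so distinct gates lie on distinct axes. Apply (E2) and Lemma \ref{L:order}.

(c) Let $y\in kU^-$ and let $k'$ be a gate of $(y,k)$. Then $A'\ne A$, because $\pi_A(y)=\pi_A(k)$. We have $d_{A'}(A,y)=L$, so (E1) gives $\pi_A(A')=\pi_A(y)=k$. Thus $k'<k$.

Let $y'\in kU^+$ and let $k'\ne k$ be a gate of $(k,y')$. Then $A'\ne A$ and $d_{A'}(A,y')=L$. So $\pi_A(A')=\pi_A(y')=kf^L$, and $k<k'$.

If both hold, the inclusions in (a) show that all these gates are gates of $(y,y')$. Conversely, a gate $k'$ of $(y,y')$ is comparable to $k$ by (b). It is a gate of $(y,k)$ if $k'<k$, and of $(k,y')$ otherwise.

(d) If $i\ge3$ and $y\notin k_iU^-$, then $\rho_{k_{i-1}}(y)\ge L-\theta$ by (a). So $y\in k_jU^+$ for all $j\le i-2$. Apply this to the largest exceptional $i$.
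\end{proof}

By (c), $N$ is positive and additive on $M$. If $u,u'\in M$, then $u$ is the gate of $(1,uu')$ in position $N(u)+1$.

A \emph{path} is a sequence $\gamma(0),\dots,\gamma(n)$ in $G$ whose consecutive terms are at distance at most $1$. Let $k_1<\dots<k_r$ be the gates of $(\gamma(0),\gamma(n))$, and put $k_0=\gamma(0)$ and $k_{r+1}=\gamma(n)$. For $1\le i\le r$, the \emph{crossing time} $t_i$ of $k_i$ is the first $t$ with $\rho_{k_i}(\gamma(t))\ge5\theta$. Put $t_0=0$ and $t_{r+1}=n$, and call $\Delta_i=t_{i+1}-t_i$ the \emph{delay} of $k_i$.

\begin{lemma}\label{L:cross}
There is a function $R\colon\mathbb N\to\mathbb N$ with the following properties.
\begin{enumerate}
\item[(a)] Suppose that $d_G(y,y')\le T$, that $|\rho_k(y)-\rho_k(y')|>\theta$, and that the interval between $\rho_k(y)$ and $\rho_k(y')$ meets $[0,L]$. Then $d_G(y,k)\le R(T)$.
\item[(b)] For any path, $0<t_1<\dots<t_r<n$. If $\Delta_i\le T$, then $d_G(\gamma(t_i),k_i)\le R(T)$.
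\end{enumerate}
In particular $N(g)\le|g|$ for all $g$.
\end{lemma}

\begin{proof}
(a) By equivariance we may assume $y=1$. There are finitely many $y'$, finitely many relevant axes by (E2), and finitely many relevant $k$ on each axis.

(b) By (E3), $\rho_{k_i}(\gamma(t_i))\in[5\theta,6\theta)$. On the other hand $\rho_{k_i}(\gamma(t_{i+1}))=L$. This holds by Lemma \ref{L:gates}(a) if $i<r$, and by definition if $i=r$. So $t_i<t_{i+1}$, and (a) applies to $\gamma(t_i)$ and $\gamma(t_{i+1})$.
\end{proof}

\begin{lemma}\label{L:close}
We have $N(g)\le N(bgb')+|b|+|b'|+4$ for all $b,g,b'\in G$. Moreover, there is a finite set $\Phi_0$ with $G=\Phi_0M\Phi_0$.
\end{lemma}

\begin{proof}
Put $y=b^{-1}$ and $y'=gb'$. By Lemma \ref{L:gates}(d), all but four gates $k$ of $(1,g)$ satisfy $y,y'\in kU^-\cup kU^+$. Those with $y\in kU^+$ are gates of $(1,y)$, so there are at most $|b|$ of them. Those with $y'\in kU^-$ are gates of $(y',g)$, so there are at most $|b'|$ of them. The rest are gates of $(y,y')$. This proves the inequality.

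If $h\notin\langle f\rangle$, then $\rho(f^ihf^j)=i+\rho(h)$, and therefore
\[
f^{L-\rho(h)}\,h\,f^{\rho(h^{-1})}\in M.
\]
In particular $M\neq\emptyset$. Fix $s\notin\langle f\rangle$. By (E1), if $|\rho(g)-\rho(s^{-1})|>\theta$ then $\rho(sg)=\rho(s)$. So for every $g$ there is $b\in\{1,s\}$ with $|\rho(bg)|\le C$. Applying this to $(bg)^{-1}$, we find $b'\in\{1,s^{-1}\}$ such that $h=bgb'$ has $|\rho(h^{-1})|\le C$. By (E3), $|\rho(h)|\le C$ as well. If $h\notin\langle f\rangle$, the displayed element differs from $g$ by bounded factors on each side. If $h\in\langle f\rangle$, then $g$ lies in a fixed finite set, and we enlarge $\Phi_0$.
\end{proof}

\section{Purely exponential growth and a growth gap}\label{S:gap}

\subsection{Counting by the number of gates}

\begin{lemma}\label{L:apriori}
There is $C_0\ge1$ such that $\sum_{N(g)\le r}\lambda^{-|g|}\le C_0(r+1)$ for all $r\ge0$.
\end{lemma}

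\begin{proof}
For $j\ge1$ let $M_j=\{u\in M:N(u)=j\}$. If $g=u_1\cdots u_m$ with $u_i\in M_j$, then $m=N(g)/j$, and $u_1\cdots u_i$ is the gate of $(1,g)$ in position $ij+1$ for $i<m$. So $M_j$ freely generates a semigroup. By Lemma \ref{L:code}, $\sum_{u\in M_j}\lambda^{-|u|}\le1$.

By Lemma \ref{L:close}, every $g$ equals $bub'$ with $b,b'\in\Phi_0$ and $u\in M$, where $N(u)\le N(g)+C$ and $|u|\le|g|+C$. Sum over $j\le r+C$.
\end{proof}

\begin{corollary}\label{C:pure}
For all $n$ we have $\lambda^n\le\#S_n\le C_0^2\lambda^n$.
\end{corollary}

\begin{proof}
Put $a_m=\lambda^{-m}\#S_m$. Since $N(g)\le|g|$, Lemma \ref{L:apriori} gives $a_0+\dots+a_n\le C_0(n+1)$. So some $m\le n$ has $a_m+a_{n-m}\le2C_0$. Then $a_n\le a_ma_{n-m}\le C_0^2$.
\end{proof}

\subsection{Geodesics rarely recross gates}

\begin{lemma}\label{L:back}
Let $\gamma$ be a geodesic from $1$ to $g\in S_n$, and let $m,T\ge1$ be integers. Put $J=\lfloor n/m\rfloor$, and $g_j=\gamma(jm)^{-1}\gamma((j+1)m)$ for $0\le j<J$. Then
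\[
\sum_jN(g_j)\le N(g)+(L+1)\frac nT+(4R(T)+L+6)J+2L.
\]
\end{lemma}

\begin{proof}
The left side counts pairs $(j,k)$, where $k$ is a gate of $(\gamma(jm),\gamma((j+1)m))$. Each pair has a crossing time $t$ and a delay, computed in the block $[jm,(j+1)m]$. We discard three kinds of pairs:
\begin{itemize}
\item those with delay greater than $T$, at most $n/T$ in all;
\item those with $t$ within $2R(T)$ of an end of the block, at most $4R(T)+2$ per block;
\item those for which $1$ or $g$ lies outside $kU^-\cup kU^+$, at most $4$ per block.
\end{itemize}
For a remaining pair, $d_G(\gamma(t),k)\le R(T)$. Since $\gamma$ is geodesic,
\begin{equation}\label{E:far}
d_G(\gamma(t'),k)>R(T)\qquad\text{for all }t'\notin(jm,(j+1)m).
\end{equation}
In particular $k$ determines $j$. At most $N(g)$ of the remaining $k$ are gates of $(1,g)$. Call the others \emph{recrossed}. For these, $1\in kU^+$ or $g\in kU^-$. So $\rho_k\circ\gamma$ goes from $L$ to $0$ on the interval $[0,jm]$ or on the interval $[(j+1)m,n]$.

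Sample $\gamma$ at the multiples of $T$, at the multiples of $m$, and at $n$. This gives a set $Y$ of at most $n/T+J+2$ points. Let $k$ be recrossed and let $A$ be its axis. In the interval just found, there are consecutive sample points $y,y'$ with $\rho_k(y)>4\theta\ge\rho_k(y')$. By \eqref{E:far} and Lemma \ref{L:cross}(a), these two values differ by at most $\theta$. So both lie in $(3\theta,5\theta]$. As $\rho_k(1)\in\{0,L\}$, the set $Y_A$ of Lemma \ref{L:branch} contains two points $kf^i$ with $3\theta<i\le5\theta$.

It follows that an axis $A$ containing a recrossed gate has $\#Y_A\ge2$, and contains at most $2\theta\,\#Y_A\le L(\#Y_A-1)$ of them. By Lemma \ref{L:branch}, there are at most $L\,\#Y$ recrossed gates. Adding the counts proves the lemma.
\end{proof}

\begin{proposition}\label{P:gap}
There is $\epsilon_0>0$ such that $\{g:N(g)\le\epsilon_0|g|\}$ has a growth gap.
\end{proposition}

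\begin{proof}
Put $\eta=1/(48C_0^3)$, and call $g$ \emph{slow} if $N(g)\le\eta|g|$. For an integer $m_0\ge1/\eta$, Lemma \ref{L:apriori} gives
\[
\sum_{m_0<m\le2m_0}\lambda^{-m}\#\{\text{slow elements of }S_m\}\le C_0(2\eta m_0+1)\le3C_0\eta m_0.
\]
So there are arbitrarily large $m$ for which $S_m$ has at most $3C_0\eta\lambda^m$ slow elements. Choose $T$ with $(L+1)/T\le\eta/8$. Then choose such an $m$ with $(4R(T)+L+6)/m\le\eta/8$. Let $\epsilon_0=\eta/8$.

If $g\in S_n$ has $N(g)\le\epsilon_0n$ and $n$ is large, Lemma \ref{L:back} gives $\sum N(g_j)\le3\eta n/8+2L\le\eta mJ/2$. So at least half of the $g_j$ are slow. The element $g$ is determined by the $g_j$ and a remainder in $B_m$. By Corollary \ref{C:pure}, the number of such $g$ is at most
\[
\#B_m\cdot2^J\,(3C_0\eta\cdot C_0^2)^{J/2}\lambda^{mJ}\le\#B_m\cdot2^{-J}\lambda^n.\qedhere
\]
\end{proof}

\section{Construction of the renewal structure}\label{S:construction}

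\subsection{Cone gates}\label{S:cone}
Fix $u_*\in M$ with $N(u_*)=1$. Such an element exists, since for $u\in M$ with $N(u)>1$ the second gate of $(1,u)$ is one. Fix integers $T\ge16/\epsilon_0$ and $D>\max\{2R(T)+T,|u_*|\}$.

Let $k_1<\dots<k_r$ be the gates of a pair $(k_0,k_{r+1})$. Call two indices $i,j\in[0,r+1]$ \emph{close} if $d_G(k_i,k_j)\le D|i-j|$. An index $j\ge1$ is
\begin{itemize}
\item \emph{left steady} if it is close to $0$, and to at least half of the indices in each interval $[j-s,j)$ contained in $[1,r]$;
\item \emph{right steady} if it is close to $r+1$, and to at least half of the indices in each interval $(j,j+s]$ contained in $[1,r]$.
\end{itemize}
Let $\cB$ be the set of $a$ with $a^{-1}\in U^-$ such that the last index $N(a)+1$ is left steady for $(1,a)$. Let $\cF$ be the set of $z\in U^+$ such that the index $1$, whose gate is the identity, is right steady for $(1,z)$. Put $\cD=\cB\cap\cF$, a subset of $M$.

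\begin{definition}
An element $k$ is a \textbf{cone gate} of $g$ if $k\in\cB$ and $k^{-1}g\in\cF$.
\end{definition}

By Lemma \ref{L:gates}(c), the cone gates of $g$ are the gates of $(1,g)$ whose index is both left and right steady.

We cannot ask that \emph{all} indices be close, because we have no useful bound on $R$, and a gate with a long delay may be very far from a geodesic. The proportion one half is chosen for the pigeonhole argument in the next lemma.

\begin{lemma}\label{L:diamond}
The following hold.
\begin{enumerate}
\item[(a)] Let $u\in M$, let $1=u_0<\dots<u_{r-1}$ be the gates of $(1,u)$, and put $u_r=u$. Then $u\in\cD$ if and only if, for each $1\le s\le r$, at least half of the $i\in(0,s]$ have $|u_i|\le Di$, and at least half of the $i\in[r-s,r)$ have $d_G(u_i,u)\le D(r-i)$. In that case $|u|\le Dr$.
\item[(b)] We have $\cB\cD\subseteq\cB$ and $\cD\cF\subseteq\cF$. In particular $\cD$ is a semigroup.
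\item[(c)] Let $a^{-1}\in U^-$, $u\in M$ and $z\in U^+\cup\{1\}$. If $au\in\cB$ and $uz\in\cF$, then $u\in\cD$.
\item[(d)] We have $u_*\in\cD$. For each $u\in M$, we have $u_*^muu_*^m\in\cD$ for all large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume the two conditions. The sets $\{i:|u_i|\le Di\}$ and $\{i:d_G(u_i,u)\le D(r-i)\}$ each contain at least $r/2+1$ of the $r+1$ indices $0,\dots,r$. So they meet, which gives $|u|\le Dr$. The definitions of $\cB$ and $\cF$ are then satisfied. Conversely, let $u\in\cD$. The two conditions are part of those definitions, except for the first one at $s=r$. That case follows from the case $s=r-1$ and the bound $|u|\le Dr$ required by $\cF$.

(b) Let $u\in\cD$ and $z\in\cF$. Then $uz\in U^+$, and the gates of $(1,uz)$ are $u_0,\dots,u_{r-1}$ followed by the $u$-translates of the gates of $(1,z)$. The indices of the gates $1$ and $u$ are close, by (a). So every index beyond $u$ that is close to the index of $u$ is close to the index of $1$. This includes the final index. An interval starting just after the gate $1$ is either covered by (a), or splits into $u_1,\dots,u_r$ and an interval starting just after $u$. At least half of each part is close to the index of $1$. Hence $uz\in\cF$. The proof that $\cB\cD\subseteq\cB$ is the same with left and right exchanged.

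(c) By Lemma \ref{L:gates}(c), the first condition in (a) follows from $uz\in\cF$, and the second from $au\in\cB$.

(d) The first assertion follows from (a), as $|u_*|<D$. The gates of $(1,u_*^muu_*^m)$ are, in order,
\begin{equation}\label{E:padded}
u_*^i\ \ (0\le i<m),\qquad u_*^mu_i\ \ (0\le i<r),\qquad u_*^muu_*^i\ \ (0\le i<m).
\end{equation}
Suppose that $m(D-|u_*|)$ exceeds all the $|u_i|$ and $d_G(u_i,u)$. Then the triangle inequality gives both inequalities of (a) at every index.
\end{proof}

Define the sets of \emph{heads}, \emph{letters}, \emph{tails} and \emph{exceptional elements} by
\[
\cA=\cB\setminus\cB\cD,\qquad\cL=\cD\setminus\cD\cD,\qquad\cZ=\cF\setminus\cD\cF,\qquad\cE=G\setminus\cB\cF.
\]

\begin{proposition}\label{P:decomp}
The set $G\setminus\cE$ consists of the products $al_1\cdots l_jz$ with $a\in\cA$, $j\ge0$, $l_i\in\cL$ and $z\in\cZ$, and each element has exactly one such expression. The semigroup $\cD$ is freely generated by $\cL$. Each of $\cA,\cL,\cZ,\cE$ has a growth gap.
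\end{proposition}

\begin{proof}
Consider factorizations $g=al_1\cdots l_jz$ with $a\in\cB$, $l_i\in\cD$ and $z\in\cF$. By Lemma \ref{L:diamond}(b), the partial products $al_1\cdots l_i$ are cone gates of $g$. Conversely, if $k<k'$ are cone gates, then $k^{-1}k'\in\cD$ by Lemma \ref{L:diamond}(c). So these factorizations correspond to the nonempty sets of cone gates of $g$. A factorization consists of a head, letters and a tail exactly when it cannot be refined, that is, when it uses all cone gates. This proves the first statement.

Induction on $N$ shows that $\cL$ generates $\cD$, and that $\cZ\neq\emptyset$. Since $1\in\cA$, freeness follows from the first statement.

Next, an element $g$ of any of the four sets has no cone gate $k\ne1$. For $\cE$ this is the definition. Suppose that $k\neq1$ is a cone gate of $g$. If $g\in\cB$, then $k^{-1}g\in M$ by Lemma \ref{L:gates}(c), and so $k^{-1}g\in\cD$ by Lemma \ref{L:diamond}(c). If $g\in\cF$, then $k\in\cD$ by the same two lemmas. So $g$ is not a head, a letter or a tail.

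Finally, take a geodesic from $1$ to any $g\in S_n$, with gates $k_1<\dots<k_r$ and delays $\Delta_0,\dots,\Delta_r$. Call $j\in[1,r]$ \emph{good} if $\sum_{i\in I}\Delta_i\le\frac T4\#I$ for every interval $I\subseteq[0,r]$ containing $j$. Cover the other indices by a minimal family of intervals violating this inequality. No index lies in three of these intervals, so at most $8n/T\le\epsilon_0n/2$ indices are not good.

Let $j$ be good. Then $\Delta_j\le T$, and $|t_i-t_j|\le T|i-j|$ for all $i$. By Lemma \ref{L:cross}(b) and the choice of $D$, the index $j$ is close to $0$, to $r+1$, and to every $i$ with $\Delta_i\le T$. An interval of $s$ indices adjacent to $j$ has total delay at most $T(s+1)/4\le Ts/2$. So at least half of its indices have delay at most $T$. Hence $k_j$ is a cone gate.

Every $g$ in the four sets therefore satisfies $N(g)\le\epsilon_0|g|/2+1$. Apply Proposition \ref{P:gap}.
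\end{proof}

\begin{lemma}\label{L:bottle}
Let $a\in\cB$, $z\in\cF$ and $\kappa\ge0$. Let $\gamma$ be a path from $a^{-1}$ to $z$ such that $|t-t'|\le d_G(\gamma(t),\gamma(t'))+\kappa$ for all $t,t'$. Then $\gamma$ passes within $4D+3R(4D)+\kappa$ of $1$.
\end{lemma}

\begin{proof}
The identity is a gate $k_j$ of $(a^{-1},z)$, and $j$ is left and right steady. Let $i^+$ be the least index greater than $j$ which is close to $j$ and either equals $r+1$ or has delay at most $4D$. Define $i^-<j$ symmetrically, with $0$ in place of $r+1$. Put $I=i^+-i^-$. By Lemma \ref{L:cross}(b), $\gamma(t_{i^\pm})$ is within $R(4D)$ of $k_{i^\pm}$. Hence
\[
t_{i^+}-t_{i^-}\le DI+2R(4D)+\kappa.
\]
At least half of the indices in each of $(i^-,j)$ and $(j,i^+)$ are close to $j$. All of these have delay greater than $4D$. So $t_{i^+}-t_{i^-}\ge2D(I-2)$. It follows that $DI\le4D+2R(4D)+\kappa$. Since $|\gamma(t_{i^+})|\le R(4D)+DI$, we are done.
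\end{proof}

\subsection{An automaton for word length}\label{S:automaton}
We now prove Theorem \ref{T:structure}. Let $G$ be any acylindrically hyperbolic group with a finite symmetric generating set $S$, and let $K$ be its maximal finite normal subgroup. Apply the preceding results to $\bar G=G/K$ with the image of $S$. Projection to $\bar G$ changes word length by at most $\kappa=\max_{g\in K}|g|$. So the two groups have the same growth rate, and growth gaps pass to preimages.

Let $\wt\cB,\wt\cF,\wt\cZ,\wt\cE$ be the full preimages in $G$. Let $\wt\cA$ and $\wt\cL$ consist of one lift of each head and of each letter. A \emph{word} is a possibly empty product of elements of $\wt\cL$. By Proposition \ref{P:decomp}, distinct words give distinct elements. Each element of $G\setminus\wt\cE$ is uniquely a product $auz$, where $a\in\wt\cA$, $u$ is a word, and $z\in\wt\cZ$.

For $a\in\wt\cB$ define the \emph{state} of $a$ to be the function
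\[
\varphi_a\colon\wt\cF\to\Z,\qquad\varphi_a(z)=|az|-|a|.
\]
Lemma \ref{L:bottle} applies to the image in $\bar G$ of a geodesic from $a^{-1}$ to $z$. So there is a constant $R_*$ such that every such geodesic meets $B_{R_*}$. Therefore
\[
\varphi_a(z)=\min_{|b|\le R_*}\big(|ab|-|a|+|b^{-1}z|\big).
\]
The integers $|ab|-|a|$ lie in $[-R_*,R_*]$. Hence the set $\cQ$ of states is finite, and
\begin{equation}\label{E:state}
|z|-2R_*\le q(z)\le|z|\qquad\text{for all }q\in\cQ,\ z\in\wt\cF.
\end{equation}
A nonempty word $u$ lies in $\wt\cF$, and $\varphi_{au}(z)=\varphi_a(uz)-\varphi_a(u)$. So the formula $\varphi_a\cdot u=\varphi_{au}$ defines an action of words on $\cQ$, and
\begin{equation}\label{E:cocycle}
q(uz)=q(u)+(q\cdot u)(z).
\end{equation}
Note that \emph{every} word can be read from \emph{every} state.

Define a $\cQ\times\cQ$ matrix by
\[
P(s)_{q,q'}=\sum_{l\in\wt\cL:\ q\cdot l=q'}s^{q(l)}.
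\]
By \eqref{E:state} and Proposition \ref{P:decomp}, it is finite and continuous near $s=1/\lambda$. By \eqref{E:cocycle}, the sum of row $q$ of $P(s)^j$ is $\sum s^{q(u)}$, taken over the words $u$ with $j$ letters. Put $P=P(1/\lambda)$.

\begin{lemma}\label{L:eigen}
There is a vector $h$ with positive entries and $Ph=h$.
\end{lemma}

\begin{proof}
Suppose that $P$ has spectral radius less than $1$. Then so does $P(s)$, for some $s>1/\lambda$ at which the series of $\wt\cA$, $\wt\cZ$ and $\wt\cE$ converge. By the decomposition above and \eqref{E:cocycle}, $\sum_{g\in G}s^{|g|}<\infty$. This contradicts $\#S_n\ge\lambda^n$. So for each $j$, some row sum of $P^j$ is at least $1$.

Let $\Sigma_j=\sum\lambda^{-|u|}$, taken over the words with $j\ge1$ letters. By Lemma \ref{L:code}, $\Sigma_j\le1$. By \eqref{E:state}, all row sums of $P^j$ lie between $\Sigma_j$ and $\lambda^{2R_*}\Sigma_j$. They therefore lie in $[\lambda^{-2R_*},\lambda^{2R_*}]$. Take for $h$ any limit point of $\frac1J\sum_{j=1}^JP^j\mathbf 1$.
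\end{proof}

Define a Markov chain on $\cQ$ which, at the state $q$, reads the letter $l$ with probability $\lambda^{-q(l)}h(q\cdot l)/h(q)$ and moves to $q\cdot l$. Let $V$ consist of one state from each closed communicating class. For $v\in V$, make the following definitions.
\begin{itemize}
\item $\Gamma_v$ is the monoid of words $u$ with $v\cdot u=v$. It is freely generated by the set $\Lambda_v$ of first return words.
\item $A_v$ is the set of products $au$, with $a\in\wt\cA$ and $u$ a word, such that $\varphi_a\cdot u=v$ and $\varphi_a\cdot u'\notin V$ for all proper prefixes $u'$ of $u$, including the empty one.
\item $Z_v$ is the set of products $uz$, with $u$ a word and $z\in\wt\cZ$, such that $v\cdot u'\ne v$ for all nonempty prefixes $u'$ of $u$.
\item $w_v$ is the function $v$ itself, with $w_v(1)=0$.
\end{itemize}
Let $E$ consist of $\wt\cE$ and the products $auz$ such that $\varphi_a\cdot u'\notin V$ for all prefixes $u'$ of $u$.

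\begin{proposition}
These data form a thick renewal structure.
\end{proposition}

\begin{proof}
(R1) Additivity and the comparison with word length are \eqref{E:cocycle} and \eqref{E:state}. For $u\in\Lambda_v$ the powers $u^j$ are distinct, so $jw_v(u)\ge|u^j|-2R_*\to\infty$. Hence $w_v(u)>0$.

(R2) After a visit to $v$, no other state of $V$ can be reached. Cut the word in $auz$ at its first and last visits to $V$. The length formula follows from \eqref{E:cocycle}.

(R3) Started at $v$, the chain reads a given $u\in\Lambda_v$ with probability $\lambda^{-w_v(u)}$. It returns to $v$ almost surely, so these numbers sum to $1$.

Let $P_V(s)$ be $P(s)$ with the columns indexed by $V$ set to zero. The matrix $P_V(1/\lambda)$ is conjugate, by $\mathrm{diag}(h)$, to the transition matrix of the chain killed on entering $V$. Since $V$ is accessible from every state, its spectral radius is less than $1$. So $\sum_jP_V(s)^j$ converges for some $s>1/\lambda$, as close to $1/\lambda$ as we like. Elements of $A_v$, $\Lambda_v$, $Z_v$ and $E\setminus\wt\cE$ consist of a word that avoids $V$ after its starting state, together with at most one head, one further letter and one tail. By \eqref{E:state}, \eqref{E:cocycle} and Proposition \ref{P:decomp}, these sets have a growth gap.

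(T1) For each $q$ in the class of $v$, choose words $b_q$ and $b_q'$ with $v\cdot b_q=q$ and $q\cdot b'_q=v$, taking $b_v$ empty. Every word $u$ satisfies $ub'_{v\cdot u}\in\Gamma_v$. So there is a finite set $\Phi$ such that
\begin{equation}\label{E:words}
\text{every word lies in }\Gamma_v\Phi,\text{ for every }v\in V.
\end{equation}

(T2) Let $H=\langle\Gamma_v\rangle$ and $H'=\langle\wt\cL\rangle$. For a letter $l$, both $b_qlb'_{q\cdot l}$ and $b_{q\cdot l}b'_{q\cdot l}$ lie in $\Gamma_v$. So $Hb_ql=Hb_{q\cdot l}$. Each letter therefore permutes the finitely many cosets $Hb_q$, and $H$ has finite index in $H'$.

The image $\bar H'$ of $H'$ in $\bar G$ contains $\cD$, and hence contains $M$ by Lemma \ref{L:diamond}(d). By Lemma \ref{L:close}, $\bar G$ is a finite union of cosets of conjugates of $\bar H'$. By Neumann's lemma \cite{Neumann}, $\bar H'$ has finite index. So $H$ has finite index in $G$.

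Finally, suppose that $\Gamma_v$ has bounded orbits in some isometric action. By \eqref{E:words}, so does the preimage of $\cD$. By Lemma \ref{L:diamond}(d), $M\subseteq\cD^{-1}\cD\cD^{-1}$. By Lemma \ref{L:close}, $G$ has bounded orbits.
\end{proof}

This completes the proof of Theorem \ref{T:structure}.

\section{Positivity of the variance}\label{S:variance}

It remains to prove Theorem \ref{T:main}(3). We use the structure just constructed, fix $v\in V$, and keep the notation of Section \ref{S:loops}.

\begin{lemma}\label{L:bounded}
If $\sigma=0$, then $\Psi$ is bounded on $\Gamma_v$.
\end{lemma}

\begin{proof}
Let $\beta_k$ be the standard deviation of $\Psi(W_k)$. By \eqref{E:defect} and \eqref{E:shadow}, there is $C'$ with $\beta_{2k}-C'\ge\sqrt2(\beta_k-C')$ for all $k$. Since $\beta_k^2/k\to0$, this forces $\beta_k\le C'$ for all $k$. The means are bounded by Theorem \ref{T:MS}. So $\Psi(W_k)$ is bounded in $L^2$.

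Fix $u=u_1\cdots u_j$ with $u_i\in\Lambda_v$. Choose $i$ uniformly in $\{0,\dots,n\}$, let $W'$ and $W''$ be independent walks with $i$ and $n-i$ steps, and put $U=W'uW''$. The density of the law of $U$ with respect to that of $W_{n+j}$ is the number of occurrences of the string $u_1,\dots,u_j$, divided by $(n+1)\mu(u_1)\cdots\mu(u_j)$. By the ergodic theorem it tends to $1$ in $L^1$ as $n\to\infty$. By \eqref{E:defect},
\[
\Psi(u)=\Psi(U)-\Psi(W')-\Psi(W'')+2(W'^{-1}x,uW''x)_x+2(u^{-1}x,W''x)_x.
\]
For large $n$, each of the five terms on the right is bounded by a constant independent of $u$, with probability at least $9/10$. For the last two this is \eqref{E:shadow}. The five events intersect, which bounds $\Psi(u)$.
\end{proof}

\begin{lemma}\label{L:excess}
There is $C$ such that, in $\bar G$, all $u\in M$ and $m\ge1$ satisfy
\[
|u|\le(2|u_*|+1)\big(|u_*^muu_*^m|-2|u_*^m|\big)+C.
\]
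\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic from $1$ to $u_*^muu_*^m$. Let $n$ be its length, and put $\xi=n-2|u_*^m|$. The gates are listed in \eqref{E:padded}. Put $T'=|u_*|+1$ and $R'=R(T')$, and call a gate \emph{fast} if its delay is at most $T'$.

Let $u_*^{m-i}$ be the last fast gate in the first group, and $t$ its crossing time; if there is none, put $i=m$ and $t=0$. Let $u_*^muu_*^j$ be the first fast gate in the third group, and $t'$ its crossing time; if there is none, put $j=m$ and $t'=n$. Then $\gamma(t)$ and $\gamma(t')$ are within $R'$ of $u_*^{m-i}$ and $u_*^muu_*^j$ respectively. Hence $t\ge|u_*^m|-i|u_*|-R'$ and $n-t'\ge|u_*^m|-j|u_*|-R'$.

Between $t$ and $t'$ there are at least $i+j-1$ delays greater than $T'$. Therefore
\[
T'(i+j-1)\le t'-t\le\xi+(i+j)|u_*|+2R',
\]
and so $i+j\le\xi+2R'+T'$. Finally, $|u|\le(t'-t)+(i+j)|u_*|+2R'\le\xi+2(i+j)|u_*|+4R'$.
\end{proof}

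\begin{proof}[Proof of Theorem \ref{T:main}(3)]
For $g\in\bar G$ write $\|g\|=d_X(x,\tilde gx)$, where $\tilde g\in G$ is a lift. This is well defined and subadditive, up to bounded additive errors. Suppose that $\sigma=0$. By Lemma \ref{L:bounded}, (R1) and \eqref{E:words}, the difference $\|g\|-\ell|g|$ is bounded on $\cD$. For $u\in M$ and large $m$, Lemma \ref{L:diamond}(d) gives
\[
\ell\,|u_*^muu_*^m|\le\|u_*^muu_*^m\|+C\le2\|u_*^m\|+\|u\|+C\le2\ell\,|u_*^m|+\|u\|+C,
\]
with constants independent of $u$ and $m$. By Lemma \ref{L:excess}, $|u|\le C\|u\|+C$ on $M$. By Lemma \ref{L:close}, the same holds on $\bar G$, and hence on $G$. The orbit map is Lipschitz, so it is a quasi-isometric embedding of $G$ in $X$. In particular $G$ is hyperbolic.
\end{proof}

\end{document}
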